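\documentclass[12pt]{article}
\usepackage{amsmath}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Hs}{\mathcal{H}}
\newcommand{\dif}[0]{\ensuremath{\,\mathrm{d}}}
\newenvironment{proof}{\par\noindent\emph{Proof.} }{\hfill$\Box$\par\medskip}

\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\dist}{dist}

\begin{document}
\title{SARD'S THEOREM FOR THE $p$-LAPLACE EQUATION IN THREE DIMENSIONS}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

{\small \textsc{Abstract:}\footnote{AMS classification 35J92, 35B38, 58K05.}
\textsf{We prove that almost every level set of a $p$-harmonic function of three variables contains no critical point. This holds for all $1<p<\infty$ and on every smooth Riemannian $3$-manifold, with a power bound for the measure of the nearly critical values. In $\R^3$ the asymptotic mean value formula holds pointwise outside a set of dimension less than two. The proof combines the Gauss--Bonnet formula with a covering argument.}}

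\section{Introduction}

A harmonic function is smooth, so by Sard's theorem its critical values form a null set. Almost every level set is then a regular hypersurface, on which one can use differential geometry. We ask whether the same is true for solutions of the $p$-Laplace equation
$$\dive(|\nabla u|^{p-2}\nabla u)\,=\,0,\qquad 1<p<\infty .$$
They are smooth outside the critical set $Z=\{\nabla u=0\}$, and in $\R^N$ even real analytic there [L]. Across $Z$ they are in general only of class $C^{1,\alpha}$. This is far too little for the general theorems: in three variables Sard's theorem fails in $C^2$, cf.\ [W], and its Sobolev version [BKK] requires three integrable derivatives.

In the plane the question is settled, since a nonconstant solution has isolated critical points [BI]. Starting from this, Lindqvist and Manfredi [LM] showed for $N=2$ and $p<9.52\ldots$ that the expansion
\begin{equation}
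\label{mean}
u(x)=\frac{p-2}{p+N}\cdot\frac12\Bigl(\max_{\overline B(x,\varepsilon)}u+\min_{\overline B(x,\varepsilon)}u\Bigr)
+\frac{N+2}{p+N}\cdot\frac{1}{|B(x,\varepsilon)|}\int_{B(x,\varepsilon)}\!u\dif y+o(\varepsilon^2),
\end{equation}
found in the viscosity sense in [MPR], is valid at every point. The restriction on $p$ was removed in [AL]. The obstacle to going further, as [LM] points out, is the lack of information about critical points in space. It is a real obstacle: Arroyo, Calder and Parviainen [ACP] have recently shown that (\ref{mean}) can fail at a critical point when $N\ge3$.

The same difficulty appears in geometry. The proofs of the Minkowski and Riemannian Penrose inequalities in [AFM] and [AMMO] follow the level sets of a $p$-harmonic potential, and have to work around the missing Sard theorem. The coarea formula only gives that $Z$ meets almost every level set in a set of zero area. The closest result that we know is due to Benatti, Pluda and Pozzetta [BPP]. They prove that almost every level set of a $p$-capacitary potential is a curvature varifold, and in dimension three they obtain a weak Gauss--Bonnet theorem for it. This leaves open the possibility that all these level sets are singular.

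We prove Sard's theorem itself in three dimensions, for every $p$, and in a quantitative form of the kind introduced by Yomdin [Y].

\begin{thm}
\label{sard}
Let $1<p<\infty$ and let $u$ be $p$-harmonic in a domain $\Omega$ of $\R^3$, or of a smooth Riemannian $3$-manifold. Then the set $u(Z)$ of critical values has Lebesgue measure zero.

More precisely, there are $\delta,d\in(0,1)$, depending only on $p$, such that for each compact $F\subset\Omega$
\begin{equation}
\label{near}
\bigl|\{u(x):\ x\in F,\ |\nabla u(x)|\le\tau\}\bigr|\;\le\;C(u,F)\,\tau^{\delta},\qquad 0<\tau<1,
\end{equation}
and $u(Z\cap F)$ has upper Minkowski dimension at most $d$.
\end{thm}

Thus almost every level set is a smooth embedded surface, real analytic in the Euclidean case. For a proper potential the regular values form an open set of full measure, and the classical Gauss--Bonnet theorem applies to the corresponding level sets. It also follows that \emph{$u$ is constant on each connected component of its critical set}. For the mean value formula we obtain the following.

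\begin{thm}
\label{mvp}
Let $1<p<\infty$ and let $u$ be $p$-harmonic in a domain of $\R^3$. The set $S$ of points where \emph{(\ref{mean})} fails satisfies
$$\Hs^{2-\delta}(S)=0\qquad\text{and}\qquad |u(S)|=0 .$$
\end{thm}

When $\Omega\subset\R^3$ and $p<3$, every $\delta\in(0,\frac{3-p}{2})$ is allowed in both theorems. For $N\ge4$ we do not obtain Sard's theorem, only a bound for the dimension of the critical part of almost every level set (Theorem \ref{high}). Nor do we settle unique continuation: our results do not prevent one exceptional level set from having interior points.

As usual, $p$-harmonic means that $u\in C(\Omega)\cap W^{1,p}_{loc}(\Omega)$ solves the equation in the sense of distributions.

The proof rests on a coincidence of scales in three dimensions. If $|\nabla u|\le\tau$ in a ball of radius $r$, the values of $u$ there fill an interval of length at most $2\tau r$. For $|\nabla u|$ to rise from $0$ to $\tau$ in such a ball costs about $\tau r$ of the integral
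$$\int\frac{|\nabla^2u|^2}{|\nabla u|}.$$
We show that this integral is finite, and then use it to pay for the critical values. For $p<3$ in $\R^3$ its finiteness is contained in a theorem of Sarsa [Sa]. To reach all $p$ we combine Bochner's identity with the Gauss--Bonnet formula on level sets. That idea is due to Stern [St], see also [BKKS], and it was used for regularized $p$-harmonic functions in [AMMO].

\section{Preliminaries}

All the assertions are local. After choosing normal coordinates and multiplying the metric and $u$ by constants, we may assume that $u$ is $p$-harmonic in $B_5\subset\R^3$ for a smooth metric $(\gamma_{ij})$, and that
$$\|\gamma_{ij}-\delta_{ij}\|_{C^2(B_5)}\le\tfrac1{100},\qquad |\nabla u|\le1 .$$
The condition on the metric is preserved when a smaller ball is dilated to $B_5$. Balls are always coordinate balls, and $B_r=B(0,r)$. The symbols $\nabla,\nabla^2,\Delta,\dive$ refer to the metric, and $\partial$ to the coordinates. Riemannian and Euclidean lengths and measures are comparable, and $|\partial^2v|\le C(|\nabla^2v|+|\nabla v|)$. Unless otherwise stated, $c$ and $C$ are positive constants depending only on $p$. \emph{Integrals containing second derivatives are taken over the set where the gradient is not zero.}

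We use the following regularity theorem [D], [T]. Bounded weak solutions of
\begin{equation}
\label{reg}
\dive\bigl((|\nabla v|^2+\sigma^2)^{\frac{p-2}{2}}\nabla v\bigr)=0,\qquad 0\le\sigma\le1,
\end{equation}
satisfy interior $C^{1,\alpha}$ estimates that are independent of $\sigma$. We need two standard consequences.

First, apply the estimate with $\sigma=0$ to a dilated and normalized copy of $u$. It shows that $f=|\nabla u|$ satisfies
\begin{equation}
\label{holder}
|f(y)-f(z)|\;\le\;C_0\Bigl(\frac{|y-z|}{r}\Bigr)^{\alpha}\sup_{B(x,2r)}f,\qquad y,z\in B(x,r),
\end{equation}
whenever $\overline B(x,2r)$ lies in the domain. Here $C_0$ and $\alpha\in(0,1)$ depend only on $p$. The same holds in $\R^N$, with constants depending also on $N$.

Second, in a ball compactly contained in $B_5$ let $v_\sigma$ solve (\ref{reg}) with $\sigma>0$ and boundary values $u$. Then $v_\sigma$ is smooth, and $v_\sigma\to u$ in $C^1_{loc}$ as $\sigma\to0$. By the Schauder estimates the convergence is in $C^2_{loc}$ outside $Z$.

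\subsection{An estimate from the Gauss--Bonnet formula}

\begin{lem}
\label{energy}
If $\overline B(x_0,2r)\subset B_5$, then
$$\int_{B(x_0,r)}\frac{|\nabla^2u|^2}{|\nabla u|}\;\le\;C\,r\sup_{B(x_0,2r)}|\nabla u| .$$
Moreover, $|\nabla u|\in W^{1,2}_{loc}(B_5)$.
\end{lem}

\begin{proof}
It is enough to prove the estimate for a smooth solution $v$ of (\ref{reg}) near $\overline B(x_0,2r)$, with $C$ independent of $\sigma>0$. Fatou's lemma then gives it for $u$. The estimate also bounds the locally Lipschitz functions $|\nabla v_\sigma|$ in $W^{1,2}_{loc}$, which gives the last assertion.

Put $g=|\nabla v|$ and $G=\sup_{B(x_0,2r)}g$. For $r\le\rho\le2r$ write $D_\rho=B(x_0,\rho)$ and
$$J(\rho)=rG+\int_{\partial D_\rho}|\nabla^2v| .$$

\emph{Step 1: two identities.} Where $g>0$, let $\nu=\nabla v/g$. In an orthonormal frame whose last vector is $\nu$, write
$$\nabla^2v=\begin{pmatrix}Q&b\\ b^T&h\end{pmatrix},$$
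where $Q$ is a $2\times2$ matrix. Then $\nabla g=b+h\nu$, and (\ref{reg}) becomes
$$\tr Q=-\kappa h,\qquad \kappa=1+(p-2)\frac{g^2}{g^2+\sigma^2}.$$
The function $\kappa$ lies between $1$ and $p-1$. Consider the vector field
$$Y=\nabla g-(\Delta v)\nu=b+\kappa h\nu .$$
Bochner's identity and the formula $\dive\nu=\tr Q/g$ give
\begin{align*}
\Delta g&=\frac{|Q|^2+|b|^2}{g}+\langle\nu,\nabla\Delta v\rangle+g\Ric(\nu,\nu),\\
\dive\bigl((\Delta v)\nu\bigr)&=\langle\nu,\nabla\Delta v\rangle+\frac{(\tr Q+h)\tr Q}{g}.
\end{align*}
Subtracting, we get
\begin{equation}
\label{first}
\dive Y=\frac{|Q|^2+|b|^2-\kappa(\kappa-1)h^2}{g}+O(g).
\end{equation}
The second fundamental form of a level surface is $Q/g$. By the Gauss equation its intrinsic curvature is $K=\det Q/g^2+O(1)$. Since $\kappa^2h^2-|Q|^2=2\det Q$, we also have
\begin{equation}
\label{second}
\dive Y=\frac{|b|^2+\kappa h^2}{g}-2gK+O(g).
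\end{equation}
The error terms come from the curvature of the metric, and their constants are absolute.

\emph{Step 2: the critical points of $v$.} Where $g$ is sufficiently small we have $\kappa\le3/2$. As $\kappa^2h^2\le2|Q|^2$, the numerator in (\ref{first}) is then at least $\frac13|Q|^2+|b|^2\ge c|\nabla^2v|^2$. Elsewhere all the terms are bounded. Hence
\begin{equation}
\label{lower}
\dive Y\ge c\,\frac{|\nabla^2v|^2}{g}-C_v\qquad\text{in } D_{2r}\cap\{g>0\},
\end{equation}
where $C_v$ may depend on $v$ and $\sigma$.

Let $\varphi$ be smooth and nondecreasing, with $\varphi=0$ on $[0,1]$ and $\varphi=1$ on $[2,\infty)$. Since $\langle Y,\nabla g\rangle=|b|^2+\kappa h^2\ge0$, we have for $s>0$
$$\int_{D_\rho}\varphi(g/s)\dive Y\;\le\;\int_{D_\rho}\dive\bigl(\varphi(g/s)Y\bigr)\;\le\;CJ(\rho).$$
Let $s\to0$. By (\ref{lower}) and monotone convergence, $|\nabla^2v|^2/g$ is integrable. Then so are $\dive Y$ and $gK$, and dominated convergence yields
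\begin{equation}
\label{flux}
\int_{D_\rho}\dive Y\le CJ(\rho).
\end{equation}
The constant $C_v$ does not appear here.

\emph{Step 3: the curvature term.} We claim that
\begin{equation}
\label{gb}
\int_{D_\rho}gK\le CJ(\rho).
\end{equation}
Since $v$ is smooth, almost every $t$ is a regular value both of $v$ and of its restriction to $\partial D_\rho$. For such $t$ the set $\Sigma_t=\{v=t\}\cap\overline D_\rho$ is a compact surface, possibly empty. Its boundary $\Gamma_t\subset\partial D_\rho$ consists of finitely many closed curves, say $n(t)$ of them.

Every component of $\Sigma_t$ has a boundary. Indeed, a closed component would enclose a region in $D_\rho$. There $v\equiv t$ by the maximum principle, which is impossible for a regular value. Therefore the Euler characteristic satisfies $\chi(\Sigma_t)\le n(t)$.

Let $\mathbf k$ be the Euclidean curvature vector of $\Gamma_t$. By Fenchel's theorem a closed curve in $\R^3$ has total curvature at least $2\pi$, so $2\pi n(t)\le\int_{\Gamma_t}|\mathbf k|$. The geodesic curvature of $\Gamma_t$ in $\Sigma_t$ satisfies $|k_{geo}|\le C(|\mathbf k|+1)\le C|\mathbf k|$, because $|\mathbf k|\ge1/\rho\ge1/5$ for a curve on $\partial D_\rho$. The Gauss--Bonnet formula now gives
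\begin{equation}
\label{fenchel}
\int_{\Sigma_t}K=2\pi\chi(\Sigma_t)-\int_{\Gamma_t}k_{geo}\;\le\;C\int_{\Gamma_t}|\mathbf k| .
\end{equation}

To estimate $\mathbf k$, let $T$ be the Euclidean unit tangent of $\Gamma_t$, let $e=(x-x_0)/\rho$, and let $\partial'v=\partial v-(\partial v\cdot e)e$ be the gradient along the sphere. Differentiating $|x-x_0|^2=\rho^2$ and $v=t$ twice along the curve, we find
$$\mathbf k\cdot e=-1/\rho,\qquad \mathbf k\cdot\partial v=-\partial^2v(T,T).$$
The vector $\mathbf k$ lies in the plane spanned by the orthogonal vectors $e$ and $\partial'v$. Thus
$$|\mathbf k|\,|\partial'v|\le|\partial^2v|+2|\partial v|/\rho .$$
We integrate (\ref{fenchel}) in $t$ and use the coarea formula, first in the ball and then on the sphere:
$$\int_{D_\rho}gK=\int_\R\int_{\Sigma_t}K\dif t\le C\int_{\partial D_\rho\cap\{\partial'v\ne0\}}\Bigl(|\partial^2v|+\frac{2|\partial v|}{\rho}\Bigr)\le CJ(\rho).$$
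This is (\ref{gb}).

\emph{Step 4: conclusion.} By (\ref{second}), (\ref{flux}) and (\ref{gb}), the integral of $(|b|^2+h^2)/g$ over $D_\rho$ is at most $CJ(\rho)$. With this known, (\ref{first}) and (\ref{flux}) give the same bound for $|Q|^2/g$. Set
$$E(\rho)=\int_{D_\rho}\frac{|\nabla^2v|^2}{g}\dif x .$$
This function is absolutely continuous. By Cauchy's inequality on the sphere,
$$E(\rho)\le CJ(\rho)\le C_1\Bigl(rG+r\sqrt{G\,E'(\rho)}\Bigr)\qquad\text{for a.e. }\rho\in(r,2r).$$
If $E(r)\le2C_1rG$, we have finished. Otherwise $E^2\le4C_1^2r^2G\,E'$ a.e.\ in $(r,2r)$. Integrating $E'/E^2$ over this interval gives $E(r)\le4C_1^2rG$.
\end{proof}

\subsection{Covering the set where the gradient is small}

This subsection is independent of the equation and of the dimension $N\ge3$. Let $f:B_4\to[0,10]$ be continuous, belong to $W^{1,2}_{loc}(\{f>0\})$, and satisfy (\ref{holder}). Constants may depend on $N$, $C_0$ and $\alpha$. We write
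$$M(x,R)=\max_{\overline B(x,R)}f .$$

\begin{lem}
\label{rise}
Let $\overline B(x,4R)\subset B_4$ and $L>0$. Suppose that
$$f(x)\le L/2,\qquad M(x,R)\ge L,\qquad M(x,4R)\le\Lambda L .$$
Then the set $A=B(x,\tfrac32R)\cap\{0.6L<f<0.9L\}$ satisfies
$$\int_A|\partial f|^2\dif y\ge cL^2R^{N-2},\qquad \dist\bigl(A,\{f\le L/2\}\bigr)\ge cR,$$
where $c$ depends also on $\Lambda$.
\end{lem}

\begin{proof}
By (\ref{holder}) there is $\theta\in(0,\frac12)$, depending only on $C_0,\alpha,\Lambda$, such that
$$|f(y)-f(z)|\le L/10\qquad\text{for } y,z\in B(x,2R),\quad |y-z|\le\theta R .$$
This gives the bound for the distance. It also shows that $B(x,\frac32R)$ contains two balls of radius $\theta R$, with $f\le0.6L$ in one and $f\ge0.9L$ in the other. The integral bound follows from Poincar\'e's inequality in $B(x,\frac32R)$, applied to $\min\{\max\{f,0.6L\},0.9L\}$.
\end{proof}

The third hypothesis in Lemma \ref{rise} is a doubling condition. No such condition is known for $p$-harmonic functions at a prescribed radius. In the next proof we therefore charge each ball to a larger concentric one, on which the condition does hold.

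\begin{lem}
\label{cover}
Let $m>0$ and $0<\tau<1$. The set $X=\{f\le\tau\}\cap\overline B_2$ can be covered by finitely many balls $B(x_i,r_i)$, with $x_i\in X$, such that
\begin{itemize}
\item[\emph{(i)}] the balls $B(x_i,r_i/5)$ are disjoint, and $c\,\tau^{\frac1\alpha+\frac m2}\le r_i\le\frac12$;
\item[\emph{(ii)}] $f\le C\tau$ in $B(x_i,2r_i)$;
\item[\emph{(iii)}] $\displaystyle\sum_i r_i^{N-2}\le C\tau^{-m}\Bigl(1+\int_{B_3\cap\{f>\tau\}}f^{m-2}|\partial f|^2\dif y\Bigr).$
\end{itemize}
The constants depend also on $m$, but not on $\tau$.
\end{lem}

\begin{proof}
Let $x\in X$. Call a dyadic number $r\le\frac12$ \emph{admissible} if
\begin{equation}
\label{adm}
M(x,R)\le2\tau(R/r)^{2/m}\qquad\text{for all dyadic }R\in[r,1].
\end{equation}
By (\ref{holder}) we have $M(x,R)\le2\tau$ for $R\le c\tau^{1/\alpha}$, and always $M(x,R)\le10$. Hence every dyadic $r\le c\tau^{1/\alpha+m/2}$ is admissible, with a smaller $c$. Let $r(x)$ be the largest admissible number. Vitali's covering lemma, applied to the balls $B(x,r(x)/5)$, gives a cover with $r_i=r(x_i)$ that satisfies (i). Property (ii) is (\ref{adm}) with $R=2r_i$.

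If $r_i<\frac12$, then $2r_i$ is not admissible. So there is a dyadic $R_i\in[2r_i,1]$ with
\begin{equation}
\label{level}
M(x_i,R_i)>L_i,\qquad L_i=2\tau\Bigl(\frac{R_i}{2r_i}\Bigr)^{2/m}\ge2\tau .
\end{equation}

Consider first the indices with $r_i=\frac12$ or $R_i\ge\frac12$. For these $r_i\ge c\tau^{m/2}$, by (\ref{level}) and $f\le10$. Disjointness gives $\sum r_i^N\le C$, so their contribution to (iii) is at most $C\tau^{-m}$.

For the remaining indices $R_i\le\frac14$, and (\ref{adm}) gives $M(x_i,4R_i)\le8^{2/m}L_i$. Also $f(x_i)\le\tau\le L_i/2$. Lemma \ref{rise} provides sets $A_i\subset B_3\cap\{f>\tau\}$ with
\begin{equation}
\label{charge}
R_i^{N-2}\le C\int_{A_i}\frac{|\partial f|^2}{f^2}\dif y .
\end{equation}
Put $\lambda(y)=(f(y)/\tau)^{m/2}$. If $y\in A_i$, then
$$R_i\asymp\dist(y,X),\qquad R_i/r_i\asymp\lambda(y).$$
The first relation follows from the distance bound in Lemma \ref{rise}, because $x_i\in X\subset\{f\le L_i/2\}$. The second follows from $f(y)\asymp L_i$. Thus the point $y$ determines both $R_i$ and $r_i$, up to constant factors. The corresponding balls $B(x_i,r_i/5)$ are disjoint and lie within distance $C\dist(y,X)$ of $y$. Comparing volumes, we see that $y$ belongs to at most $C\lambda(y)^N$ of the sets $A_i$. Summing over the remaining indices and using (\ref{charge}), we get
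$$\sum r_i^{N-2}\le C\sum\int_{A_i}\lambda^{2-N}\frac{|\partial f|^2}{f^2}\dif y\le C\int_{B_3\cap\{f>\tau\}}\lambda^{2}\,\frac{|\partial f|^2}{f^2}\dif y .$$
Since $\lambda^2=(f/\tau)^m$, this proves (iii).
\end{proof}

\subsection{A gain in the exponent}

We return to $N=3$, and from now on $g=|\nabla u|$. Lemma \ref{energy} bounds the integral by a sum of radii, while Lemma \ref{cover} bounds a sum of radii by the integral. Together they improve the exponent, in a manner similar to the self-improvement of Hardy's inequality [KZ].

\begin{lem}
\label{gain}
There is $\delta=\delta(p)\in(0,1)$ such that
\begin{equation}
\label{better}
\int_{B_3}\frac{|\nabla^2u|^2}{|\nabla u|^{1+\delta}}\;\le\;C .
\end{equation}
\end{lem}

\begin{proof}
By dilation and a finite covering it suffices to bound the integral over $B_1$. To keep the sublevel sets away from the boundary, put
$$\eta(x)=(|x|-1)_+^2,\qquad f=g+\eta,$$
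and define a measure on $B_4$ by
$$\dif\mu=\Bigl(\frac{|\nabla^2u|^2}{g}\,\mathbf 1_{\{g>0\}}+\mathbf 1_{\{|x|>1\}}\Bigr)\dif x .$$
Then $0\le f\le10$ in $B_4$, and $f\in W^{1,2}_{loc}$ by Lemma \ref{energy}. Since $\partial g=0$ a.e.\ on $Z$, we have $|\partial f|^2\dif x\le Cf\dif\mu$.

If $\eta$ does not vanish identically in $B(x,r)$, then $\sup_{B(x,2r)}\eta\ge r^2$. Together with $|\partial\eta|=2\sqrt\eta$, this shows that $\eta$ satisfies (\ref{holder}), and hence so does $f$. Together with Lemma \ref{energy}, it shows that
\begin{equation}
\label{ball}
\mu(B(x,r))\le Cr\sup_{B(x,2r)}f\qquad\text{when }\overline B(x,2r)\subset B_4 .
\end{equation}
In particular $\mu(B_3)\le C$.

For $0<\tau<1$ the set $\{f\le\tau\}$ lies in $B_2$. Cover it as in Lemma \ref{cover}, with $m=\frac12$, and apply (\ref{ball}) to each ball. We obtain
\begin{equation}
\label{tail}
\mu(\{f\le\tau\})\le C\tau\sum r_i\le C\tau^{1/2}\Bigl(1+\int_{B_3\cap\{f>\tau\}}f^{-1/2}\dif\mu\Bigr).
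\end{equation}
Let $0<\delta\le\frac14$ and $0<s<1$. The integral $I_s=\int_{B_3}\max\{f,s\}^{-\delta}\dif\mu$ is finite. By Fubini's theorem and (\ref{tail}),
\begin{align*}
I_s&\le\mu(B_3)+\delta\int_s^1\tau^{-1-\delta}\mu(\{f\le\tau\})\dif\tau\\
&\le C+C\delta\int_{B_3\cap\{f>s\}}f^{-1/2}\int_0^{f}\tau^{-\frac12-\delta}\dif\tau\dif\mu\;\le\;C+C_2\,\delta\,I_s ,
\end{align*}
where the constants are independent of $\delta$ and $s$. Fix $\delta$ so that $C_2\delta\le\frac12$. Then $I_s\le2C$. Now let $s\to0$ and recall that $f=g$ in $B_1$.
\end{proof}

\paragraph{An explicit exponent for $p<3$.} Sarsa [Sa] has proved that a $p$-harmonic function in a domain of $\R^N$ satisfies
\begin{equation}
\label{sarsa}
|\nabla u|^{\frac{m-2}{2}}\nabla u\in W^{1,2}_{loc}\qquad\text{if}\qquad m>\frac{(p-1)(N-2)}{N-1}.
\end{equation}
Take $N=3$ and $m=1-\delta$. In the Euclidean case the integral in (\ref{better}) is then finite for every $\delta\in(0,\frac{3-p}{2})$. Only the finiteness of this integral is used below, so all these values of $\delta$ are allowed in Theorems \ref{sard} and \ref{mvp}.

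\section{Verification of Sard's Theorem}

From here on the constants may depend on $u$ and on the exponents chosen. Apply Lemma \ref{cover} with $f=g$ and $m=1-\delta$. By (\ref{better}), the set $\{g\le\tau\}\cap\overline B_2$ is covered by balls $B(x_i,r_i)$ with
$$\sum r_i\le C\tau^{\delta-1}.$$
In each of these balls $g\le C\tau$, so its image under $u$ is an interval of length at most $C\tau r_i$. Hence
$$\bigl|u\bigl(\{g\le\tau\}\cap\overline B_2\bigr)\bigr|\;\le\;C\tau\sum r_i\;\le\;C\tau^{\delta}.$$
A compact set $F$ is covered by finitely many such coordinate balls, and (\ref{near}) follows. Letting $\tau\to0$ and exhausting $\Omega$ by compact sets, we get $|u(Z)|=0$.

By Lemma \ref{cover}(i), the number of balls is at most $C\tau^{-a}$, where $a=\frac3\alpha+\frac32$. So $u(Z\cap\overline B_2)$ can be covered by
$$C\tau^{-a}+C\tau^\delta/\ell$$
intervals of length $\ell<1$. The choice $\tau=\ell^{1/(a+\delta)}$ makes this number $C\ell^{-d}$, with $d=a/(a+\delta)<1$. Theorem \ref{sard} is proved.

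\medskip
In higher dimensions the same covering gives a weaker conclusion.

\begin{thm}
\label{high}
Let $u$ be $p$-harmonic in a domain of $\R^N$, $N\ge4$. If $m\ge1$ and $m>\frac{(p-1)(N-2)}{N-1}$, then
$$\Hs^{N-1-\frac2m}\bigl(Z\cap\{u=t\}\bigr)=0\qquad\text{for a.e. }t\in\R .$$
In particular, $\Hs^{N-3}(Z\cap\{u=t\})=0$ for a.e.\ $t$ when $1<p<2+\frac1{N-2}$.
\end{thm}

\begin{proof}
Normalize $u$ as before and put $s=N-1-\frac2m>0$. Choose $m'<m$ in the range (\ref{sarsa}), and apply Lemma \ref{cover} to $f=g$ with the exponent $m'$. Then $\sum r_i^{N-2}\le C\tau^{-m'}$ and $\sum r_i^N\le C$. The $s$-dimensional Hausdorff content of $Z\cap\overline B_2\cap\{u=t\}$ is at most a constant times
$$\Phi_\tau(t)=\sum r_i^{s}\,\mathbf 1_{u(B(x_i,r_i))}(t).$$
By H\"older's inequality,
$$\int_\R\Phi_\tau\dif t\le C\tau\sum r_i^{N-\frac2m}\le C\tau\Bigl(\sum r_i^{N-2}\Bigr)^{\frac1m}\Bigl(\sum r_i^{N}\Bigr)^{1-\frac1m}\le C\tau^{1-\frac{m'}{m}} .$$
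Let $\tau\to0$ along a sequence. By Fatou's lemma the content, and therefore the Hausdorff measure, vanishes for almost every $t$.
\end{proof}

\section{The Mean Value Formula in Space}

It remains to prove Theorem \ref{mvp}. Outside $Z$ the function $u$ is smooth with a nonzero gradient, and there (\ref{mean}) is a consequence of Taylor's formula, see [MPR] and [LM]. Thus $S\subset Z$, and $|u(S)|=0$ by Theorem \ref{sard}.

Let $x\in S\cap B_1$, and write $M(r)=\max_{\overline B(x,r)}g$. If $M(r)=o(r)$, then $u(y)-u(x)=o(|y-x|^2)$, and (\ref{mean}) holds because its two coefficients have sum one. Hence the numbers $q_j=4^jM(4^{-j})$ satisfy $q_j\ge c_x>0$ for infinitely many $j$.

Given such a $j$, let $i$ be the largest index in $\{1,\dots,j\}$ with $q_{i-1}\le4q_i$, and let $i=0$ if there is none. Since $g\le1$, we have
$$4^i\ge q_i\ge4^{j-i}q_j\ge4^{j-i}c_x .$$
So $q_i\ge c_x$, and $i\to\infty$ as $j\to\infty$. We have found arbitrarily small radii $R=4^{-i}$ with
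$$M(R)\ge c_xR,\qquad M(4R)\le16M(R).$$
Lemma \ref{rise}, with $f=g$ and $L=M(R)$, gives
$$\int_{B(x,2R)}\frac{|\nabla^2u|^2}{g^{1+\delta}}\;\ge\;c\,L^{1-\delta}R\;\ge\;c\,c_x^{1-\delta}R^{2-\delta}.$$
By Lemma \ref{gain} the integrand, extended by zero to $Z$, is a function $w\in L^1(B_3)$. For any integrable $w\ge0$ and $0\le s<3$, the set of points where
$$\limsup_{R\to0}R^{-s}\int_{B(x,R)}w\dif y>0$$
has $\Hs^s$-measure zero [EG, Section 2.4.3]. Taking $s=2-\delta$, we obtain $\Hs^{2-\delta}(S\cap B_1)=0$. A countable covering of the domain completes the proof of Theorem \ref{mvp}.

\end{document}
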